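\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{thmA}{Theorem A}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\B}{\mathbf B}
\newcommand{\jj}{\mathbf j}
\newcommand{\kk}{\mathbf k}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cW}{\mathcal W}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}

\title[A Kaplan--Yorke dichotomy]{A Kaplan--Yorke dichotomy for analytic solenoidal attractors in every dimension}
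\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider real analytic skew products
$$F:\T\times\B_d\to\T\times\B_d,\qquad F(x,y)=(bx \bmod 1,\ g(x,y)),$$
whose fibre maps are contracting embeddings of the unit ball of $\R^d$. No linearity, conformality, domination, transversality or genericity is assumed, and $F$ need not be injective. We prove that the dimension of the SRB measure is given by the Kaplan--Yorke formula, unless the attractor is an analytic graph or uncountably many unstable arcs lie in one analytic hypersurface. If the fibre maps are affine, with linear part depending on $x$, or generate a semigroup of polynomial maps of bounded degree, the formula holds as soon as one slice of the attractor is Zariski dense.
\end{abstract}

\maketitle

\section{Introduction}

Kaplan and Yorke \cite{KY} predicted that the dimension of a strange attractor can be read from its Lyapunov exponents. This paper describes how the prediction can fail for the SRB measure of a real analytic solenoid.

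Let $\T=\R/\Z$, let $\B_d$ be the closed unit ball of $\R^d$, and let $b\ge2$ be an integer. Throughout the paper
\begin{equation}\label{eq:F}
F(x,y)=\big(bx\bmod 1,\ g_x(y)\big),
\end{equation}
where $(x,y)\mapsto g_x(y)$ is real analytic near $\T\times\B_d$, and each $g_x$ embeds $\B_d$ in its interior with $\|Dg_x\|<1$. The \emph{solenoidal attractor} is $K_F=\bigcap_nF^n(\T\times\B_d)$, and $K_x$ denotes its slice over $x$. The attractor is a union of unstable curves, one for each backward orbit of the base. Their pieces are called \emph{unstable arcs}.

The SRB measure $\omega$ of $F$ has Lyapunov exponents $\log b>0>-\chi_1\ge\dots\ge-\chi_d$. Its \emph{Lyapunov dimension} is
\begin{equation}\label{eq:dimL}
\dim_L\omega=1+\inf_{w>0}\frac{\log b+\sum_j(w-\chi_j)^+}{w}.
\end{equation}
This equals $d+1$ if $\sum_j\chi_j\le\log b$. Otherwise it equals $1+k+(\log b-\chi_1-\dots-\chi_k)/\chi_{k+1}$, where $k$ is maximal with $\chi_1+\dots+\chi_k\le\log b$. By Ledrappier \cite{Led81}, one always has $\dim_H\omega\le\dim_L\omega$.

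\medskip
{\bf Historical remarks.}
Alexander and Yorke \cite{AY} showed that equality can fail for piecewise linear maps. Tsujii \cite{Ts} treated $g_x(y)=\gamma y+\phi(x)$ on the line, for $b\gamma>1$ and generic $\phi$. Building on \cite{Ho14,BHR,RS}, Ren obtained a dichotomy for \emph{every} analytic $\phi$, first for real $\gamma$ \cite{Ren1}, then for complex $\gamma$ whose argument is an irrational multiple of $\pi$ \cite{Ren2}. The second paper sets two goals: to dispense with transversality when $d\ge2$, and to reach nonlinear strange attractors.

For a constant linear part in $\R^d$, Galli, Passaglia and Ulliana \cite{GPU} obtain the expected dimension for almost every $\phi$. Nonlinear thin solenoids with $d=2$ are studied under transversality by Mohammadpour, Przytycki and Rams \cite{MPR}, who single out the general analytic case as a challenge. For iterated function systems the formula is known under separation and irreducibility assumptions. See \cite{BHR,Ra,LPZ} for affine systems, and Li, Pan, Tong and Xu \cite{LPTX} for dominated nonlinear systems in the plane.

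\medskip
{\bf Main findings.}
We treat all maps \eqref{eq:F}. Say that $F$ has \emph{bounded degree} if all compositions $g_{x_1}\circ\dots\circ g_{x_n}$ are polynomial maps of uniformly bounded degree. Examples are the affine maps $g_x(y)=A(x)y+\phi(x)$ and triangular polynomial maps.

\begin{mainthm}
For every $d\ge1$ and every map \eqref{eq:F}, at least one of the following holds:
\begin{enumerate}
\item[(i)] $K_F$ is the graph of a real analytic map $\T\to\B_d$;
\item[(ii)] some real analytic hypersurface contains uncountably many distinct unstable arcs over a common interval;
\item[(iii)] $\dim_H\omega=\dim_L\omega$.
\end{enumerate}
Moreover, if $F$ has bounded degree, then (iii) holds unless every slice $K_x$ lies in an algebraic hypersurface of $\R^d$.
\end{mainthm}

Hypersurfaces in (ii) need not be closed. This alternative is impossible for $d=1$, and cannot be omitted for $d\ge2$. Indeed, for $b=2$ and $g_x(y)=(\frac12y_1,\frac14y_2+\frac12\cos2\pi x)$, the attractor lies in $\{y_1=0\}$ and $\dim_H\omega\le\frac32<2=\dim_L\omega$.

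The condition in the last sentence of the theorem is easy to test. Suppose $g_0$ is affine with multiplicatively independent eigenvalues. Then $K_0$ is Zariski dense once it contains a point off the $d$ invariant complex hyperplanes of $g_0$.

The proof also gives a nonlinear version of the SRB dichotomy of \cite{Ren2}, with no irrationality assumption.

\begin{corollary}\label{cor:hol}
Let $d=2$ and let each $g_x$ be holomorphic. If the multiplier of $g_0$ at its fixed point is not real, then either (i) holds or $\dim_H\omega=\min\{3,1+\log b/\chi_1\}$.
\end{corollary}

Alternative (iii) gives $\dim_HK_F\ge\dim_L\omega$, hence $\dim_HK_F=d+1$ when $\sum_j\chi_j\le\log b$. In general $K_F$ may be larger than $\omega$, and we do not compute its dimension. Without the bounded degree assumption, we also do not know whether the failure of (iii) forces the whole attractor into a hypersurface.

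\medskip
{\bf Organization.}
Sect.~\ref{sec:main} states Theorem A and derives the results above. Sect.~\ref{sec:pre} collects tools from Ledrappier--Young theory. In Sect.~\ref{sec:pat} we show that a loss of dimension confines certain conditional measures to subvarieties. Sect.~\ref{sec:move} follows these measures along unstable curves, and Sect.~\ref{sec:A} proves Theorem A.

\section{Theorem A and proof of Main Theorem}\label{sec:main}

\subsection{Expression of $K_F$}
Let $\Z_b$ be the ring of $b$-adic integers $\jj=\sum_{n\ge1}j_nb^{n-1}$, and write $\jj_n=j_1\dots j_n$. The compact group
$$\Omega=(\R\times\Z_b)/\{(n,-n):n\in\Z\}$$
contains $\R$ as a dense subgroup. Each $s\in\Omega$ is uniquely $(x,\jj)$ with $x=x(s)\in[0,1)$. Haar measure $\PP$ is the product of Lebesgue measure and the uniform Bernoulli measure. The automorphism $Ts=bs$ is a Bernoulli shift, and $T^{-1}(x,\jj)=((x+j_1)/b,\,j_2j_3\dots)$. Put
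$$S(s)=\lim_{n\to\infty}g_{x(T^{-1}s)}\circ\dots\circ g_{x(T^{-n}s)}(0).$$
Then $S(Ts)=g_x(S(s))$. The map $(x,S)$ sends $\Omega$ onto $K_F$ and $\PP$ to $\omega$. The unstable curves are $t\mapsto(x+t,S(s+t))$.

Fix $\rho>0$, $\theta<1$ and a thin metric neighbourhood $\mathbf U$ of $\B_d$ in $\C^d$ with the following property. On $\{|\mathrm{Im}\,x|<2\rho\}\times\mathbf U$ the map $g$ is holomorphic and takes values in a compact subset of $\mathbf U$, while $\|Dg_x\|\le\theta$ and $(Dg_x)^{-1}$ is bounded. Then $t\mapsto S(s+t)$ is holomorphic for $|\mathrm{Im}\,t|<2\rho$.

Identities between measurable objects are meant almost everywhere. We identify a map with the partition into its level sets. A measurable partition $\xi\ge x$ is \emph{invariant} if $T\xi=\xi\vee j_1$. Then $T^n$ carries the conditional measure of $\xi$ at $T^{-n}s$ to that of $\xi\vee\jj_n$ at $s$. Put $h(\xi)=H(j_1\mid\xi)$. The chain rule and Birkhoff's theorem give
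\begin{equation}\label{eq:h}
H(\jj_n\mid\xi)=nh(\xi),\qquad-\tfrac1n\log\PP(\jj_n\mid\xi)\to h(\xi).
\end{equation}
In particular, the conditional measures have no atoms if $h(\xi)>0$. If $X\circ T=a(X)$, where the bijection $a$ depends $\xi$-measurably on $s$, then $\xi\vee X$ is invariant.

\subsection{Theorem A}
For an invariant partition $\kappa$, let $\kappa_n(s)$ be the support of the conditional measure of $\kappa\vee\jj_n$ at $s$. Thus $\kappa_n(s)=T^n\kappa_0(T^{-n}s)$.

\begin{thmA}
Suppose $\dim_H\omega\ne\dim_L\omega$. Then there are an invariant partition $\kappa$ with $h(\kappa)>0$ and an integer $0\le p<d$ such that the following hold for a.e. $s$.
\begin{enumerate}
\item[(A.1)] For some $n$ and $\eps>0$, the arcs $\{(x+t,S(s'+t)):|t|<\eps\}$ with $s'\in\kappa_n(s)$ lie in a real analytic submanifold $\cM(s)$ of dimension $p+1$. The vertical tangent spaces of $\cM(s)$ at $(x,S(s))$ form a measurable $Dg$-invariant field of $p$-planes.
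\item[(A.2)] For a.e. $t\in\R$, every analytic function on $\B_d$ which vanishes on $S(\kappa_0(s+t))$ vanishes on $S(\kappa_n(s)+t)$ for large $n$.
\item[(A.3)] If $F$ has bounded degree, a nonzero polynomial vanishes on $S(\kappa_0(s))$.
\end{enumerate}
\end{thmA}

{\bf Explanations of Theorem A.}
If the formula fails, some projection of $\omega$ along strong stable leaves has deficient dimension, although a projected point does not determine its past. We generate $\kappa$ by the \emph{patterns} seen from that point. These are measurable objects on which the dynamics acts only by rescaling, up to subexponential distortion.

Given all patterns, the measure looks the same from each of its points. This forces it to have full dimension in an algebraic variety (Theorem~\ref{thm:structure}), which must therefore be proper. On the other hand, the small scale patterns persist along unstable curves. So the varieties move with these curves, first formally (Theorem~\ref{thm:move}) and then analytically.

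No inverse theorem for convolutions is used. The use of stabilizers of rescaled measures goes back to Katok and Spatzier \cite{KS}, and that of sceneries as rigid invariants to Hochman \cite{Ho12}. Comparing fine structure before and after an unstable move is modelled on the drift argument of Benoist and Quint \cite{BQ}. The group structure of $\Z_b$ was brought into these problems by Gao and Shen \cite{GS}.

\subsection{Proof of Main Theorem}
Call a measurable map $X:\Omega\to\R^D$ an \emph{affine factor} if $X\circ T=A(x)X+c(x)$, with $A,c$ measurable and $A(x)$ invertible.

\begin{lemma}\label{lem:odometer}
If an affine factor $X$ is invariant under translation by some $\kk\in\Z_b\setminus\{0\}$, then $X$ is a function of $x$.
\end{lemma}
\begin{proof}
Let $\mathcal F(s)\subset L^0(\Z_b)$ be the span of $1$ and the coordinates of $\mathbf i\mapsto X(s+\mathbf i)$. Then
\begin{equation}\label{eq:calF}
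\mathcal F(T^{-1}s)=\{f(b\,\cdot):f\in\mathcal F(s)\}.
\end{equation}
So the map $\mathcal F$ is invariant under translation by every $T^{-n}\kk$. These elements generate a dense subgroup. Indeed, a character $r\in\Z[1/b]$ which kills them satisfies $r\kk\in b^n\Z_b$ for all $n$, so $r=0$. Hence $\mathcal F$ is a.e. constant.

Its value is then a finite-dimensional translation invariant subspace of $L^0(\Z_b)$. A continuous finite-dimensional representation of $\Z_b$ has open kernel. So for some $n$ all $f\in\mathcal F$ are constant on $b^n\Z_b$. By \eqref{eq:calF}, $\mathcal F$ consists of constants.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Suppose two different points $s$ and $s+\kk$ give the same unstable arc. By analyticity and the density of $\R$ in $\Omega$, the map $S$ is invariant under translation by $\kk$. By Lemma~\ref{lem:Y} below there are injective maps $Y_x$ such that $Y_x(S)$ is an affine factor. So $S$ is a function of $x$ by Lemma~\ref{lem:odometer}, and (i) holds.

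Thus, if (i) and (iii) fail, the arcs in (A.1) are distinct. They are uncountably many because $h(\kappa)>0$. This gives (ii).

Now let $F$ have bounded degree and let (iii) fail. Let $\mathcal P_q$ be the finite-dimensional span of all $P\circ g_{x_1}\circ\dots\circ g_{x_n}$ with $n\ge0$ and $\deg P\le q$. Each $g_x$ acts bijectively on it. Put
$$\cI_n(s,t)=\{f\in\mathcal P_q:f=0\text{ on }S(\kappa_n(s)+t)\},\qquad\cI(s)=\cI_0(s,0).$$
Since $\cI(Ts)\circ g_x\subset\cI(s)$, the field $\cI$ is invariant, of constant dimension $r$. By (A.3) we may choose $q$ so that $r>0$.

By analyticity, $\dim\cI_n(s,t)$ equals its minimum $r_n(s)$ for a.e. $t$. We have $r_0\le r_n=r_0\circ T^{-n}$, so $r_n=r_0\le r$. Hence $\cI_n(s,t)=\cI_0(s,t)$ for a.e. $t$. Now (A.2) gives $\cI(s+t)\subset\cI_0(s,t)$, and equality follows by comparing dimensions. So $\cI(\cdot+t)$ is $\kappa$-measurable for a.e. $t\in\R$, and by continuity in measure for all $t$.

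The $\sigma$-algebra generated by $x$ and these maps is invariant under $\R$, hence under $\Omega$. It therefore consists of the sets invariant under a closed subgroup of $\Z_b$. This subgroup is nontrivial, since $\kappa$ is not the partition into points. Lemma~\ref{lem:plucker} below encodes $\cI$ by an affine factor, so $\cI$ is a function of $x$ by Lemma~\ref{lem:odometer}. Thus a nonzero element of $\mathcal P_q$ vanishes on $K_x$ for a.e. $x$, and by compactness for every $x$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hol}]
Here $\chi_1=\chi_2$. Suppose (iii) fails. If $p=0$, two arcs in (A.1) coincide, so (i) holds. If $p=1$, then $\arg g_x'(S)$ is a measurable coboundary modulo $\pi$. By Liv\v sic's regularity theorem \cite{Li} it vanishes at the fixed point, contrary to the hypothesis.
\end{proof}

\section{Ledrappier--Young theory and entropy}\label{sec:pre}

\subsection{Cocycles}
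A \emph{cocycle} is a measurable map $A:\T\to GL_D(\R)$ with $\log\|A^{\pm1}\|$ integrable. We write $A^n(s)=A(b^{n-1}x)\cdots A(x)$ and $A^{-n}(s)=A^n(T^{-n}s)^{-1}$. The flag of slow Oseledets subspaces depends only on $x$. In measurable orthonormal bases adapted to it, $A$ is block triangular and each diagonal block has a single exponent. A measurable field of subspaces with $AW(s)\subset W(Ts)$ is invariant, and $W(s)$ is the sum of its intersections with the Oseledets spaces.

\begin{lemma}\label{lem:plucker}
An invariant field of subspaces has a Pl\"ucker vector of the form $e(x)+\Psi(s)$. Here $e(x)$ is a unit vector, and $\Psi\perp e(x)$ is an affine factor whose linear part is a cocycle with negative exponents.
\end{lemma}
\begin{proof}
The Pl\"ucker line lies in one Oseledets space of the exterior power $\wedge A$. So it projects to an invariant line in a quotient $V/V'$ of consecutive slow spaces. Ledrappier's invariance principle \cite{Led86} says that an invariant line field of a cocycle with a single exponent depends only on $x$.

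Let $e(x)\in V\ominus V'$ be a unit vector representing this line. Then $\wedge A\,e(x)\equiv\alpha(x)e(bx)$ modulo $V'$. The Pl\"ucker line contains a unique vector $e(x)+\Psi$ with $\Psi\in V'$. The map $\Psi$ is an affine factor with linear part $\alpha^{-1}(\wedge A)|_{V'}$.
\end{proof}

We also use the following form of the Oseledets theorem \cite{GQ}.

\begin{theorem}\label{thm:MET}
Let $L(s)$ be a bounded measurable family of compact operators on a separable Hilbert space. For all $\lambda>0$ outside a discrete set there is a measurable splitting $E^\lambda(s)\oplus V^\lambda(s)$ with the following properties. The space $E^\lambda$ has finite dimension, $L$ maps $E^\lambda(s)$ isomorphically onto $E^\lambda(Ts)$, and $L$ maps $V^\lambda(s)$ into $V^\lambda(Ts)$. The norm of the projection $P^\lambda$ onto $E^\lambda$ grows subexponentially along orbits. For products starting or ending at a.e. $s$,
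$$\lim\tfrac1n\log\|L^n|_{V^\lambda}\|<-\lambda,\qquad\lim\tfrac1n\log\|(L^n|_{E^\lambda})^{-1}\|<\lambda.$$
\end{theorem}

Consequently $V^\lambda$ consists of the vectors with forward exponent less than $-\lambda$. Likewise, $E^\lambda$ consists of the vectors having a backward orbit with growth rate less than $\lambda$. If $L$ depends only on $x$, then so does $V^\lambda$, and the quotient by $V^\lambda$ carries a cocycle.

\subsection{Linearization}
Let $\mathsf H$ be the real Hilbert space of square integrable holomorphic functions on $\mathbf U$ which are real at real points. On $\mathsf H^*$ define compact operators by $(L_x\eta)(f)=\eta(f\circ g_x)$, so that $L_x\delta_y=\delta_{g_x(y)}$. From now on $E^\lambda$ and $V^\lambda$ refer to these operators.

Let $g^n$ be a composition of $n$ fibre maps. If the $q$-jet of $f$ vanishes at a point of $g^n(\B_d)$, then Taylor's formula gives
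\begin{equation}\label{eq:taylor}
\|f\circ g^n\|\le C_q\theta^{n(q+1)}\|f\|.
\end{equation}
Let $\mathcal D^q(s)$ be the span of the $\partial^\alpha\delta_{S(s)}$ with $|\alpha|\le q$. By \eqref{eq:taylor}, each $E^\lambda(s)$ lies in some $\mathcal D^q(s)$. Conversely, each $\mathcal D^q(s)$ lies in some $E^\lambda(s)$, because $L_x:\mathcal D^q(s)\to\mathcal D^q(Ts)$ has a uniformly bounded inverse.

The annihilator $1^\perp$ of the constants contains $V^\lambda$ and is uniformly contracted. Fix a large $\lambda$, and let $-w_1>\dots>-w_r$ be the exponents on $1^\perp/V^\lambda(x)$. They are negative. Let $Y_x(y)$ be the class of $\delta_y-\delta_0$ in this quotient, written in adapted coordinates. Let $Y_{x,l}$ consist of its first $l$ blocks, and put
$$(z_1,\dots,z_r)=Y_x(S(s)),\qquad k_l=\#\{j:\chi_j\le w_l\}.$$
The maps $Y_x$ are real analytic, uniformly bounded and uniformly Lipschitz.

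\begin{lemma}\label{lem:Y}
The following hold for a.e. $s$.
\begin{enumerate}
\item $Y_x$ is injective, and each $(z_1,\dots,z_l)$ is an affine factor with bounded translation part.
\item Each $\chi_j$ is one of the $w_i$, and $DY_{x,l}$ has rank $k_l$ at $S(s)$.
\item If $F$ has bounded degree, then $Y_x$ is polynomial.
\end{enumerate}
\end{lemma}
\begin{proof}
Equivariance is clear. We have $\|L^n(\delta_y-\delta_{y'})\|\asymp|g^ny-g^ny'|\ge c^n|y-y'|$, which gives (1) for large $\lambda$. Similarly $\|L^n\partial_v\delta_y\|\asymp|Dg^n(y)v|$, which gives (2). By \eqref{eq:taylor}, for large $q$ every functional which kills $\mathcal P_q$ lies in $V^\lambda$. So $(V^\lambda)^\perp\subset\mathcal P_q$, which gives (3).
\end{proof}

\subsection{Ledrappier--Young formula}
Let $\xi$ be invariant. A \emph{block over $\xi$} is a bounded measurable vector $z$ with $z\circ T=A(x)z+c$, where $c$ is $\xi$-measurable and the cocycle $A$ has a single exponent $-w<0$.

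\begin{lemma}\label{lem:block}
The law of $z$ given $\xi$ is a.s. exact dimensional, of dimension $h_0/w$, where $h_0=h(\xi)-h(\xi\vee z)$.
\end{lemma}
\begin{proof}
We follow \cite{FH}. Let $\mu_s$ be this law, and fix a large $J$. Let $e^{-f_r(s)}$ be the probability that $s'$ has the same first $J$ digits as $s$, given $s'\in\xi(s)$ and $|z(s')-z(s)|\le r$. By \cite[Proposition 3.5]{FH}, $\sup_rf_r$ is integrable and $f_r\to f_0=-\log\PP(\jj_J\mid\xi\vee z)$ as $r\to0$. Also $\E(f_\infty-f_0)=Jh_0$. Invariance gives
$$\log\mu_s(B(z(s),r))=f_r(s)-f_\infty(s)+\log\mu_{T^{-J}s}\big(z(T^{-J}s)+A^{-J}(s)B(0,r)\big).$$
The last set lies between the balls of radii $r/\|A^J(T^{-J}s)\|$ and $r\|A^{-J}(s)\|$. Iterate $n$ times and apply Maker's ergodic theorem \cite{Ma}. We find that $\log\mu_s(B(z(s),r))$ is
\begin{itemize}
\item at most $-nJh_0+o(n)$ for $r=\prod_{0\le i<n}\|A^{-J}(T^{-iJ}s)\|^{-1}$;
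\item at least $-nJh_0-o(n)$ for $r=(1+2\sup|z|)\prod_{1\le i\le n}\|A^J(T^{-iJ}s)\|$.
\end{itemize}
So the local dimensions lie between $Jh_0/\E\log\|A^{-J}\|$ and $-Jh_0/\E\log\|A^J\|$. Let $J\to\infty$.
\end{proof}

Put
$$\zeta_l=x\vee z_1\vee\dots\vee z_l,\qquad\gamma_l=\frac{h(\zeta_{l-1})-h(\zeta_l)}{w_l},\qquad\Gamma_l=\gamma_1+\dots+\gamma_l.$$

\begin{proposition}\label{prop:LY}
If $\Gamma_l\ge k_l$ for every $l$ with $h(\zeta_l)>0$, then $\dim_H\omega=\dim_L\omega$.
\end{proposition}
\begin{proof}
The lower local dimension of a measure on a product of Euclidean spaces is at least that of its marginal plus that of its conditional measures \cite[Lemma 11.3.1]{LY}. Since $Y_x$ is Lipschitz, Lemma~\ref{lem:block} gives $\dim_H\omega\ge1+\Gamma_r$.

If $h(\zeta_r)>0$, then $\Gamma_r\ge k_r=d$. Otherwise let $l$ be the first index with $h(\zeta_l)=0$. Since $h(\zeta_0)=\log b$,
$$\log b=\sum_{i\le l}w_i\gamma_i=w_l\Gamma_l-\sum_{i<l}(w_{i+1}-w_i)\Gamma_i\le w_l\Gamma_l-\sum_j(w_l-\chi_j)^+.$$
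In both cases $1+\Gamma_r\ge\dim_L\omega$ by \eqref{eq:dimL}. The upper bound for $\dim_H\omega$ is \cite{Led81}.
\end{proof}

\subsection{Conditioning on little information}
We write $I(\cdot\,;\cdot\mid\cdot)$ for conditional mutual information.

\begin{lemma}\label{lem:sample}
Let $\xi$ be invariant and let $X:\Omega\to\R^D$ be measurable. Let $W(s)$ be the linear span of the support of the law of $X$ given $\xi$. Let $R_m$ be random variables on an extension of $\Omega$ with $I(R_m;\jj\mid\xi\vee\jj_m)=o(m)$. Then there are integers $n=n(m)\ge m$ with $n/m\to1$ and the following property.

Let $s_1,s_2,\dots$ be conditionally independent copies of $s$ given $\xi\vee\jj_n\vee R_m$. For each $\eps>0$ there are $N,C$ such that, for large $m$, with probability at least $1-\eps$ every $v\in W(T^{-n}s)$ can be written as
$$v=\sum_{a\le N}c_aX(T^{-n}s_a),\qquad\sum|c_a|\le C|v|.$$
\end{lemma}
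\begin{proof}
Choose $J,K\to\infty$ with $JK=o(m)$ and $I(R_m;\jj\mid\xi\vee\jj_m)=o(K)$. By the chain rule, some $n\in[m,m+JK]$ satisfies $I(R_m;\jj_{n+J}\mid\xi\vee\jj_n)=o(1)$.

Consider the joint law of $\xi(T^{-n}s)$ and the first $J$ digits of $T^{-n}s_1,\dots,T^{-n}s_N$. By Pinsker's inequality it is $o(1)$-close in total variation to the corresponding law for $N$ samples which are independent given $\xi$. For large $N$, the values of $X$ at such samples span $W$ with probability close to $1$. Spanning with bounded coefficients is stable under small perturbations inside $W$. Finally, $X$ is a limit in probability of functions of $(x,\jj_J)$, and each $T^{-n}s_a$ has law $\PP$. The lemma follows.
\end{proof}

\section{Patterns and algebraic structure}\label{sec:pat}

\begin{definition}
Let $G=\prod_iGL_{d_i}(\R)$ be a finite product, acting continuously on a compact metric space $\mathcal C$. Let $\bar A:\T\to G$ be a cocycle each of whose factors has a single exponent. A measurable map $\Lambda:\Omega\to\mathcal C$ with $\Lambda_{Ts}=\bar A(x)\Lambda_s$ is called a \emph{pattern}.
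\end{definition}

Fix $l\le r$. In the rest of the paper, $\kappa\le\zeta_l$ is the partition generated, modulo null sets, by $x$ and all $\zeta_l$-measurable patterns. Countably many patterns suffice, and a finite tuple of patterns is a pattern. So $\kappa$ is invariant, and
\begin{equation}\label{eq:kappa}
h(\kappa)=\inf_\Lambda H(j_1\mid x\vee\Lambda)\ge h(\zeta_l).
\end{equation}
The goal of this section is the following theorem.

\begin{theorem}\label{thm:structure}
For a.e. $s$, the set $Y_{x,l}(S(\kappa_0(s)))$ lies in a real algebraic variety of dimension at most $\Gamma_l$.
\end{theorem}

It follows by induction from a statement about one block.

\begin{proposition}\label{prop:orbit}
Let $\xi\ge\kappa$ be invariant. Let $z$ be a block over $\xi$ with exponent $-w$, and suppose $\xi':=\xi\vee z\le\zeta_l$. Let $\Psi$ be a $\xi'$-measurable affine factor whose linear part is a cocycle with negative exponents. Then the law of $X=(z,\Psi)$ given $\xi$ is a.s. carried by a semialgebraic set of dimension $h_0/w$, where $h_0=h(\xi)-h(\xi')$.
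\end{proposition}

Write $X\circ T=a_s(X)$. The affine map $a_s$ of $\R^D$ is $\xi$-measurable, with linear part $A=A_z\oplus A_\Psi$. Let $\mu_s$ be the law of $X$ given $\xi$. Let $W(s)$ be the direction of the affine span of its support. This is an invariant field.

\subsection{Oseledets spaces on a graph}

\begin{lemma}\label{lem:frame}
The Oseledets splitting of $W(s)$ is $\xi'$-measurable.
\end{lemma}
\begin{proof}
Let $s=(x,\jj)$ and $\tilde s=(x,\tilde\jj)$ be conditionally independent given $\xi'$. Let $z^{(m)}$ be the grid cube of side $e^{-mw}$ containing $z$. Since $\|A_z^m\|=e^{-mw+o(m)}$ in probability, $H(z^{(m)}\mid\xi\vee\jj_m)=o(m)$. By Lemma~\ref{lem:block}, $H(z^{(m)}\mid\xi)=mh_0+o(m)$. Hence $H(\tilde\jj_m\mid\xi\vee z^{(m)})=mh(\xi')+o(m)$, and
$$I(\tilde\jj_m;\jj\mid\xi\vee\jj_m)\le H(z^{(m)}\mid\xi\vee\jj_m)+H(\tilde\jj_m\mid\xi\vee z^{(m)})-mh(\xi')=o(m).$$

Apply Lemma~\ref{lem:sample} to $(1,X)$ and $R_m=\tilde\jj_m$, taking copies $(s_a,\tilde s_a)$ of the pair $(s,\tilde s)$. With high probability, every $v\in W(s)$ satisfies
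$$A^{-n}(s)v=\sum c_aX(T^{-n}s_a),\qquad\sum c_a=0,\qquad\sum|c_a|\le C|A^{-n}(s)v|.$$
Then $v=\sum c_aX(s_a)=\sum c_aX(\tilde s_a)$, so $A^{-m}(\tilde s)v=\sum c_aX(T^{-m}\tilde s_a)$. Each $T^{-m}\tilde s_a$ has law $\PP$. Thus, with probability as close to $1$ as we wish, $|A^{-m}(\tilde s)v|\le C'|A^{-n}(s)v|$ on $W(s)$ for infinitely many $m$.

By symmetry, each $v\in W(s)$ has the same backward growth rate at $s$ and at $\tilde s$. The forward rates depend only on $x$. Together these rates determine the splitting.
\end{proof}

\subsection{Construction of a pattern}
Write $A_\Psi$ in adapted coordinates. Let $\bar A$ be the direct sum of $A_z$ and the diagonal blocks of $A_\Psi$. Let $\mathbf N$ be the group of affine maps which translate $z$, and act on $\Psi$ by an affine map whose linear part is block triangular with identity diagonal blocks. This group is unipotent, and conjugation by $\bar A^n(s)$ contracts it.

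Let $\Theta_s\in\mathbf N$ be the element which sends $X(s)$ to $0$, and whose linear part sends the Oseledets spaces of $A_\Psi$ to the coordinate blocks. Then $\Theta_{Ts}a_s=\bar A\Theta_s$. With $a^k_s=a_{T^{k-1}s}\cdots a_s$, put
$$\nu^k_s=\Theta_s\,(a_s^k)^{-1}\mu_{T^ks}.$$
The measure $(a^k_s)^{-1}\mu_{T^ks}$ depends only on $\xi(s)$ and is carried by $X(s)+W(s)$. So $\nu_s^k$ is $\xi'$-measurable by Lemma~\ref{lem:frame}. Moreover,
\begin{equation}\label{eq:nu}
\bar A\nu_s^{k}=\nu_{Ts}^{k-1},\qquad\nu^k_s=\Theta_s\Theta_{s'}^{-1}\nu^k_{s'}\quad\text{for }s'\in\xi(s).
\end{equation}

We do not need the measures $\nu^k_s$ to converge, because we can average their logarithms. Fix a large $M$ and put $\varphi(y)=(1+|y|^2)^{-M/2}$. For an invertible affine map $u$ let
$$\ell^k_s(u)=\log\int\varphi(u^{-1}y)\,d\nu_s^k(y).$$
View affine maps as elements of $GL_{D+1}(\R)$. Then
$$|\ell^k_s(uu')-\ell^k_s(u)|\le M\log\max(\|u'\|,\|u'^{-1}\|).$$
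The functions with this property, modulo constants, form a compact convex metrizable space $\mathcal C$. The affine group acts continuously on $\mathcal C$ by left translation.

By weak compactness in $L^2$ and Mazur's lemma, some convex combinations of the tails of the sequence $K^{-1}\sum_{k=1}^K\ell^k_s$ converge a.e. in $\mathcal C$. Call the limit $\Lambda_s$. The first identity in \eqref{eq:nu} gives $\Lambda_{Ts}=\bar A\Lambda_s$. So $\Lambda$ is a $\zeta_l$-measurable pattern. \emph{By the definition of $\kappa$, it is $\xi$-measurable.}

Let $U_s$ be the stabilizer of $\Lambda_s$ in $\mathbf N$. It is closed, and $U_{Ts}=\bar AU_s\bar A^{-1}$. It is also connected. Otherwise the positive distance from $\id$ to the other components would tend to $0$ along orbits, contradicting Poincar\'e recurrence.

The second identity in \eqref{eq:nu} gives $\Theta_s\Theta_{s'}^{-1}\in U_s$ for a.e. $s'\in\xi(s)$. This element sends $0$ to $\Theta_sX(s')$. Therefore
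\begin{equation}\label{eq:carried}
\Theta_s\mu_s\ \text{ is carried by the orbit }\ U_s\cdot0.
\end{equation}
The orbit is a semialgebraic manifold, since the exponential map of $U_s$ is polynomial and onto. Its tangent space $\mathfrak t_s$ at $0$ is an $\bar A$-invariant field. Let $-\tau$ be the sum of the exponents on $\mathfrak t_s$.

\subsection{The dimension of the orbit}

\begin{lemma}\label{lem:tau}
We have $\tau\le h_0$.
\end{lemma}
\begin{proof}
Put $\beta=\E[\Lambda_s(\bar A^{-1})-\Lambda_s(\id)]$. By equivariance and Birkhoff's theorem,
\begin{equation}\label{eq:beta}
\Lambda_s(\bar A^n(s)^{-1})-\Lambda_s(\id)=n\beta+o(n).
\end{equation}

\emph{Step 1: $\beta\le h_0$.} Let
$$d_k(s)=\ell^k_s(\bar A^{-1})-\ell_s^k(\id)=\ell^{k-1}_{Ts}(\id)-\ell^k_s(\id).$$
These functions have a common integrable bound, and
$$\sum_{k=1}^Kd_k(T^{K-k}s)=\ell^0_{T^Ks}(\id)-\ell^K_s(\id)\le-\ell_s^K(\id).$$
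The density of $\mu_s$ with respect to $(a^K_s)^{-1}\mu_{T^Ks}$, at the point $X(s)$, is $\PP(\jj_K\mid\xi')/\PP(\jj_K\mid\xi)$ evaluated at $T^Ks$. By \eqref{eq:h}, this density is at most $e^{K(h_0+\eps)}$ on a set whose $\mu_s$-measure tends to $1$ in probability. Hence $-\ell^K_s(\id)\le K(h_0+2\eps)$ with probability tending to $1$. Uniform integrability gives $\limsup K^{-1}\sum_{k\le K}\E d_k\le h_0$, and so $\beta\le h_0$.

\emph{Step 2: $\tau\le\beta$.} We may assume $\mathfrak t_s\neq0$. By recurrence, for a.e. $s$ there are $C$ and infinitely many $n$ with the following property. The Lie algebra of $U_{T^ns}$ has a subspace $\mathfrak c$ which $v\mapsto v\cdot0$ maps onto $\mathfrak t_{T^ns}$, with $|v\cdot0|\ge\|v\|/C$.

Take such an $n$, large, and a small $\eps>0$. Put $Q=\bar A^n(s)$ and $\delta=e^{-2\eps n}$. Let $v$ be uniformly distributed in the $\delta$-ball of $\mathfrak c$. We claim that
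\begin{equation}\label{eq:average}
\E_v\,\varphi(Q^{-1}e^vy)\le e^{-n(\tau-O(\eps))}\varphi(y)\qquad\text{for all }y\in\R^D.
\end{equation}

If $|y|\ge4\delta$, then $|e^vy|\ge|y|/3$. Since $Q^{-1}$ expands at a definite exponential rate, \eqref{eq:average} holds when $M$ is large in terms of the exponents.

Let $|y|<4\delta$. The orthogonal projection $\pi$ onto $\mathfrak t_s$ preserves the Oseledets spaces of $\bar A$, which are mutually orthogonal. So $\pi_n=Q\pi Q^{-1}$ is a projection onto $\mathfrak t_{T^ns}$ of norm at most $e^{\eps n}$. The derivative of $v\mapsto\pi_ne^vy$ therefore differs from $v\mapsto v\cdot0$ by $O(e^{-\eps n})$, and this map is uniformly bi-Lipschitz on the ball. Since $|Q^{-1}y'|\ge|Q^{-1}\pi_ny'|$ for all $y'$, the left side of \eqref{eq:average} is at most
$$C'\delta^{-D}\int_{\mathfrak t_{T^ns}}\varphi(Q^{-1}y')\,dy'\le C''\delta^{-D}\,|\det Q|_{\mathfrak t_s}|.$$
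This proves \eqref{eq:average}.

Put $u=Q^{-1}e^{-v}Q\in U_s$. Jensen's inequality and \eqref{eq:average} give, for every $k$,
$$\E_v\,\ell^k_s(u)\le\ell_s^k(Q^{-1})-n(\tau-O(\eps)).$$
This inequality passes to $\Lambda_s$. Since $u$ fixes $\Lambda_s$ modulo constants, $\Lambda_s(u)+\Lambda_s(u^{-1})=2\Lambda_s(\id)$. As $v$ is symmetric, $\E_v\Lambda_s(u)=\Lambda_s(\id)$. Comparing with \eqref{eq:beta} gives $\tau\le\beta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:orbit}]
The connected group $U_s$ translates $z$ by the vectors of a subspace $E$, which is the projection of $\mathfrak t_s$. By \eqref{eq:carried} and Lemma~\ref{lem:block}, $h_0\le w\dim E$. Also $w\dim E\le\tau$, with equality only if $\dim\mathfrak t_s=\dim E$. Now Lemma~\ref{lem:tau} gives $\dim\mathfrak t_s=h_0/w$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
Let $\xi_i=\kappa\vee\zeta_i$ for $0\le i\le l$. Let $Z_i(s)$ be the Zariski closure of the support of the law of $(z_1,\dots,z_l)$ given $\xi_i$. Since $Z_l$ is a point, it suffices to prove that $\dim Z_{i-1}\le\gamma_i+\dim Z_i$.

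For each $q$, the polynomials of degree at most $q$ which vanish on $Z_i$ form an invariant field for the induced cocycle. By ergodicity, $\dim Z_i$ is constant, and for some $q$ these polynomials define $Z_i$ almost surely. Let $\Psi$ be the affine factor which Lemma~\ref{lem:plucker} attaches to this field. It is $\xi_i$-measurable.

Apply Proposition~\ref{prop:orbit} to $\xi_{i-1}$, $z_i$ and $\Psi$. Given $\xi_{i-1}$, the varieties $Z_i$ belong a.s. to a semialgebraic family with at most $h_0/w_i$ parameters. Discard the members of dimension greater than $\dim Z_i$. The union of the others is semialgebraic, of dimension at most $h_0/w_i+\dim Z_i$. Its Zariski closure has the same dimension and contains $Z_{i-1}$.

Finally, the law of $z_i$ given $\zeta_{i-1}$ is carried by a set of dimension $\gamma_i$. So is its law given the finer partition $\xi_{i-1}$. Hence $h_0/w_i\le\gamma_i$ by Lemma~\ref{lem:block}.
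\end{proof}

\section{Moving along unstable curves}\label{sec:move}

In this section $x,x',\jj$ are independent, $s=(x,\jj)$ and $s'=(x',\jj)$.

\subsection{Persistence of patterns}
We use the cross-section theorem of Kechris \cite{Ke}, in the cocompact form due to Conley; see \cite[\S2]{Sl}. Let $G$ act on $\mathcal C$ as above, and let $\mathcal O$ be a compact symmetric neighbourhood of $\id$. Then there is a Borel set $\mathcal C_0$ such that $\mathcal O^2\mathcal C_0=\mathcal C$, and $\mathcal Oc\cap\mathcal C_0=\{c\}$ for all $c\in\mathcal C_0$.

\begin{lemma}\label{lem:persist}
Let $R_N$ be finite-valued $\kappa$-measurable functions with $H(R_N\mid x\vee\jj_N)=o(N)$. Then $H(R_N(s')\mid\kappa(s)\vee x')=o(N)$.
\end{lemma}
\begin{proof}
Put $h=h(\kappa)$ and fix $\eps>0$. By \eqref{eq:kappa}, choose a pattern with $H(j_1\mid x\vee\Lambda)<h+\eps$. Using a finite partition of $\mathcal C$ with null boundaries, we see that $H(j_1\mid x\vee\Lambda')<h+2\eps$ whenever $\Lambda'$ is close enough to $\Lambda$ in probability.

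Take $\eps'>0$ small, then $J$ large, and let $\mathcal O=\{u:\|u^{\pm1}-\id\|\le e^{-\eps'J}\}$. Choose $\sigma_s=u_s\Lambda_s\in\mathcal C_0$, where $u_s\in\mathcal O^2$ is a measurable function of $\Lambda_s$. We need two properties of $\sigma$.

First, for $0\le i\le J$ the point $\bar A^{-i}(s)\sigma_s$ is determined by $x\vee\jj_i\vee\sigma$. It equals $(\bar A^{-i}(s)u_s\bar A^{-i}(s)^{-1})\Lambda_{T^{-i}s}$. The blocks of $\bar A^{-i}$ have distortion $e^{o(J)}$, so this point is close to $\Lambda_{T^{-i}s}$ in probability. By the chain rule,
\begin{equation}\label{eq:sigma1}
H(\jj_J\mid x\vee\sigma)\le J(h+2\eps).
\end{equation}

Second, $\sigma_{T^{-J}s}=u_{T^{-J}s}\bar A^{-J}(s)u_s^{-1}\sigma_s$. Up to a nonrandom central factor, the group element here is a matrix $u$ such that $k=\lceil\log\max\|u^{\pm1}\|\rceil$ is $o(J)$ in $L^1$. Record $k$, and the entries of $u$ to precision $e^{-k-2\eps'J}$. The record has entropy $O(\eps'J)$ and determines $u$ up to left multiplication by $\mathcal O$. Together with $\sigma_s$, it therefore determines $\sigma_{T^{-J}s}$. So for small $\eps'$,
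\begin{equation}\label{eq:sigma2}
H(\sigma\circ T^{-J}\mid\sigma)\le\eps J.
\end{equation}

By \eqref{eq:sigma1}, there is a finite-valued function $c$ of $\sigma$ with $H(\jj_J\mid x\vee c)\le J(h+3\eps)$. Let $C=(c\circ T^{-kJ})_{0\le k\le N/J}$. The chain rule and \eqref{eq:sigma2} give, up to $o(N)$,
$$H(\jj_N\mid x\vee C)\le N(h+3\eps),\qquad H(C\mid\kappa)\le\eps N.$$
In particular $H(\jj_N\mid\kappa\vee C)\ge N(h-\eps)-o(N)$. Since $R_N$ is $\kappa$-measurable,
$$H(R_N\mid x\vee C)\le H(\jj_N\mid x\vee C)-H(\jj_N\mid\kappa\vee C)+o(N)\le4\eps N+o(N).$$
The points $T^{-n}s$ and $T^{-n}s'$ have law $\PP$ and differ by $(x'-x)/b^n$. By Lusin's theorem, $H(C(s')\mid C(s))=o(N)$. Passing from $\kappa(s)$ to $C(s)$, then to $C(s')$, then to $R_N(s')$, we obtain $H(R_N(s')\mid\kappa(s)\vee x')\le5\eps N+o(N)$.
\end{proof}

\subsection{Linearization of the unstable curves}
Let $\Delta$ be the $\rho$-neighbourhood of $[0,1]$ in $\C$. Let $\mathcal H$ be the Hilbert space of square integrable holomorphic maps $\Delta\to\mathsf H^*\otimes\C$ which are real on the real axis. Put
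$$\hat\delta_\jj(t)=\delta_{S((0,\jj)+t)},\qquad(\cL_j\eta)(t)=L_{(t+j)/b}\,\eta\big((t+j)/b\big).$$
The $\hat\delta_\jj$ are uniformly bounded, the $\cL_j$ are compact by Montel's theorem, and $\cL_j\hat\delta_\jj=\hat\delta_{j\jj}$. Theorem~\ref{thm:MET}, applied to $\cL_{\lfloor bx\rfloor}$, gives splittings $\mathcal E^\lambda(\jj)\oplus\mathcal V^\lambda(x)$ with projections $\hat P^\lambda_s$. From now on $\lambda$ is any threshold admissible for both $L$ and $\cL$.

Let $\cW(s)$ be the closed span of the $\hat\delta_{\mathbf i}$ with $(x,\mathbf i)\in\kappa_0(s)$, and put $\cW^\lambda(s)=\hat P^\lambda_s\cW(s)$.

\begin{theorem}\label{thm:move}
The space $\cW^\lambda(x,\jj)$ depends only on $\jj$.
\end{theorem}
\begin{proof}
Put $Z(s)=\cW(s)+\mathcal V^\lambda(x)$. Then $Z(s)\cap\mathcal E^\lambda(\jj)=\cW^\lambda(s)$. By symmetry it suffices to prove that $\cW^\lambda(s)\subset Z(s')$.

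The field $Z/\mathcal V^\lambda$ is $\kappa$-measurable and invariant under the quotient cocycle. Let $R^m$ be its cell in a grid of mesh $e^{-2\lambda m}$ on the Grassmannian. By Lemma~\ref{lem:plucker}, for a large constant $K$, the data $x\vee\jj_{Km}$ locate this field to within $e^{-2\lambda m}$ with probability tending to $1$. Hence $H(R^m\mid x\vee\jj_{Km})=o(m)$.

By Lemma~\ref{lem:persist}, $H(R^m(s')\mid\kappa(s)\vee x')=o(m)$. Since $x'$ is independent of $s$, Lemma~\ref{lem:sample} applies to $\kappa$, to $X=\hat\delta_\jj\bmod\mathcal V^\lambda(x)$ and to $R_m=(x',R^m(s'))$.

Let $s_a=(x,\jj^a)$ be the samples. Almost surely $\hat\delta_{\jj^a}\in Z(x',\jj^a)$ and $R^m(x',\jj^a)=R^m(s')$. Therefore
$$\operatorname{dist}(\hat\delta_{\jj^a},Z(s'))=O(e^{-2\lambda m}).$$
A unit vector $v\in\cW^\lambda(s)$ equals $\cL^nv_n$, where $v_n\in\cW^\lambda(T^{-n}s)$ and $\|v_n\|\le e^{\lambda n}$ for large $n$. Represent $v_n$ modulo $\mathcal V^\lambda$ by Lemma~\ref{lem:sample}, and apply $\cL^n$. With probability at least $1-\eps$ we get
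$$v=\sum c_a\hat\delta_{\jj^a}+\cL^n\eta,\qquad\eta\in\mathcal V^\lambda,\qquad\|\eta\|+\sum|c_a|=O(e^{\lambda n}).$$
Here $\|\cL^n\eta\|\to0$ and $n/m\to1$. Letting $m\to\infty$ and then $\eps\to0$ gives $v\in Z(s')$.
\end{proof}

\section{The proof of Theorem A}\label{sec:A}

\subsection{Germs in the fibres}

\begin{lemma}\label{lem:germ}
There are an integer $p$ and, for a.e. $s$, a germ $\cN(s)$ at $S(s)$ of a $p$-dimensional real analytic submanifold of $\B_d$, with the following property. An analytic germ vanishes on $\cN(s)$ if and only if it vanishes on $S(\kappa_n(s))$ for some $n$. Moreover $g_x\cN(s)=\cN(Ts)$.
\end{lemma}
\begin{proof}
Let $p(s)$ be the least dimension of an analytic submanifold containing some $S(\kappa_n(s))$. It is $T$-invariant, hence constant. Let $\cN$ be a connected submanifold of this dimension containing $S(\kappa_n(s))$.

Suppose $f$ vanishes on $S(\kappa_n(s))$ but not on $\cN$. Choose a point of $S(\kappa_n(s))$ where the order of vanishing $k$ of $f|_\cN$ is least. Some derivative of order $k-1$ has nonzero gradient there and vanishes on $S(\kappa_n(s))$. So $p<\dim\cN$ on a relatively open part of $\kappa_n(s)$. This part has positive conditional measure, which is impossible for a.e. $s$. Uniqueness and equivariance of the germ follow.
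\end{proof}

Let $\mathcal T(s)$ be the set of $\eta\in\bigcup_q\mathcal D^q(s)$ which kill all germs vanishing on $\cN(s)$.

\begin{lemma}\label{lem:T}
For a.e. $s=(x,\jj)$ we have $\mathcal T(s)\cap E^\lambda(s)=\{\eta(x):\eta\in\cW^\lambda(\jj)\}$.
\end{lemma}
\begin{proof}
Let $W(s)\subset\mathsf H^*$ be the closed span of the $\delta_y$ with $y\in S(\kappa_0(s))$. Evaluation at $x$ is bounded and intertwines $\cL$ with $L$. It therefore intertwines $\hat P^\lambda$ with $P^\lambda$. So the right side is $P^\lambda W(s)$. By the Hahn--Banach theorem $\mathcal T(s)\subset W(s)$, which gives one inclusion.

Conversely, let $v\in P^\lambda W(s)$, and let $v_n\in P^\lambda W(T^{-n}s)$ be its backward orbit. By recurrence, for infinitely many $n$ we have $v_n=P^\lambda\eta_n$ with $\eta_n\in W(T^{-n}s)$ and $\|\eta_n\|\le C\|v_n\|$. Then $v_k=\lim_nL^{n-k}\eta_n\in W(T^{-k}s)$ for every $k$. If a germ $f$ vanishes on $\cN(s)$, then for large $k$ the function $f\circ g^k$ belongs to $\mathsf H$ and vanishes on $S(\kappa_0(T^{-k}s))$. Hence $v(f)=v_k(f\circ g^k)=0$.
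\end{proof}

\subsection{Analytic dependence}
Choose linear coordinates $y=(y',y'')\in\R^p\times\R^{d-p}$ in which a.e. $\cN(s)$ is a graph over $y'$. A generic choice works. With the origin moved to $S(s)$, write this graph as $y''=\sum_{|\alpha|\ge1}c_\alpha(s)y'^\alpha$.

Fix $q$. The $c_\alpha$ with $|\alpha|\le q$ are the unique coefficients for which $\mathcal T(s)\cap\mathcal D^q(s)$ kills $y''-\sum_{|\alpha|\le q} c_\alpha y'^\alpha$. Take $\lambda$ with $\mathcal D^q\subset E^\lambda$. For $\eta\in\cW^\lambda(\jj)$, the coefficients of $\eta(x)$ in the basis $\partial^\alpha\delta_{S(x,\jj)}$ are holomorphic in $x$. By Lemma~\ref{lem:T} and Cramer's rule, each $c_\alpha(\cdot,\jj)$ agrees a.e. with a meromorphic function.

Thus, for a.e. $s$, there is a holomorphic germ $t\mapsto J_q(s,t)$ with values in the manifold of $q$-jets of complex $p$-dimensional submanifolds. It equals the $q$-jet of $\cN(s+t)$ for $t=0$ and for a.e. real $t$. By the identity theorem,
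\begin{equation}\label{eq:jets}
J_q(Ts,bt)=g_{x+t}\,J_q(s,t).
\end{equation}
By recurrence, \eqref{eq:jets} extends $J_q(s,\cdot)$ to $|t|<2\rho$. We write $c_\alpha(s,t)$ for its coefficients.

\begin{lemma}\label{lem:converge}
For a.e. $s$ there are $C,\eps>0$ such that $|c_\alpha(s,t)|\le C^{|\alpha|}$ for all $\alpha$ and all complex $|t|<\eps$.
\end{lemma}
\begin{proof}
Consider the radii $r\le1$ for which $J_q(s,t)$ is the jet of a holomorphic graph, with slope at most $1$, over the $r$-ball of its tangent space. Let $e^{-u_q(s,t)}$ be their supremum. Put $M_q(s)=\sup_{|t|\le\rho}u_q(s,t)<\infty$.

By the Schwarz lemma and the inverse function theorem, applying $g_{x+t}$ changes $u_q$ by at most a constant $C_0$ independent of $q$. So \eqref{eq:jets} gives
\begin{equation}\label{eq:M1}
M_q(s)\le C_0n+\sup_{|t|\le\rho b^{-n}}u_q(T^{-n}s,t).
\end{equation}

Choose $K$, $\rho_1\le\rho$ and a set $\mathcal G$ of positive measure such that, for $s\in\mathcal G$:
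\begin{itemize}
\item the coefficients $c_\alpha(s,t)$ with $|\alpha|=1$ are bounded by $K$ on $|t|\le\rho_1$;
\item $\sup_qu_q(s,t)\le K$ on at least half of the real interval $[-\rho_1/2,\rho_1/2]$.
\end{itemize}
The second condition can be met because a.e. $\cN(s+t)$ is an analytic germ.

For $s\in\mathcal G$, all $c_\alpha(s,\cdot)$ are holomorphic on $|t|<\rho_1$. By Cauchy's estimates, $u_q$ differs there by $O_K(1)$ from the subharmonic function
$$\max_{2\le|\alpha|\le q}\frac{\log^+|c_\alpha(s,t)|}{|\alpha|-1}.$$
The two-constants theorem gives $\vartheta<1$ and $K'$, independent of $q$, such that
\begin{equation}\label{eq:M2}
\sup_{|t|\le\rho_1/2}u_q(s,t)\le\vartheta M_q(s)+K'\qquad(s\in\mathcal G).
\end{equation}

Take $n_0$ with $\rho b^{-n_0}\le\rho_1/2$, and let $R$ be the first return map of $T^{-n_0}$ to $\mathcal G$. By \eqref{eq:M1} and \eqref{eq:M2}, $M_q\le\vartheta M_q\circ R+f$ on $\mathcal G$, where $f$ is integrable and independent of $q$. Recurrence gives $\liminf_k\vartheta^kM_q\circ R^k=0$. Hence $\sup_qM_q\le\sum_k\vartheta^kf\circ R^k<\infty$ on $\mathcal G$. By \eqref{eq:M1}, $\sup_qM_q<\infty$ almost everywhere. Cauchy's estimates finish the proof.
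\end{proof}

So the series $\Phi_s(t,y)=y''-\sum c_\alpha(s,t)y'^\alpha$, with origin at $S(s+t)$, converges near $(0,S(s))$. Let $\cM(s)$ be the set of real points $(x+t,y)$ with $\Phi_s(t,y)=0$, in a neighbourhood so small that $\Phi_s$ has bounded derivatives and the slices are connected. It is an analytic submanifold of dimension $p+1$. Its slice over $x+t$ represents $\cN(s+t)$ for $t=0$ and for a.e. small $t$. By \eqref{eq:jets}, $F$ maps the germ of $\cM(s)$ to that of $\cM(Ts)$.

\begin{lemma}\label{lem:contain}
For a.e. $s$ there is $n$ such that $\Phi_s(t,S(s'+t))\equiv0$ for all $s'\in\kappa_n(s)$.
\end{lemma}
\begin{proof}
Choose $k=k(s)$ so large that $\Phi_s(0,\cdot)$ vanishes on $S(\kappa_k(s))$, and that $\Phi_s(t,g_t^k(\cdot))$ is bounded and holomorphic on $\mathbf U$ for small $t$. Here $g^k_t$ is the composition of the fibre maps from $T^{-k}(s+t)$ to $s+t$. For $s'\in\kappa_k(s)$ write
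$$\Phi_s(t,S(s'+t))=\sum_{i\ge1}a_i(s,s')t^i.$$

\emph{The coefficients are flat.} Let $G_i(\eta)$ be the coefficient of $t^i$ in the pairing of $\eta(x(T^{-k}s)+t/b^k)$ with $\Phi_s(t,g^k_t(\cdot))$. This is a continuous functional on $\mathcal H$. It takes the value $a_i(s,s')$ on the vector $\hat\delta$ of $T^{-k}s'$. By Lemma~\ref{lem:T}, applied at a.e. small $t$, it kills $\cW^\lambda(T^{-k}s)$ for every $\lambda$. For $s'\in\kappa_n(s)$, the $\mathcal V^\lambda$-component of that vector $\hat\delta$ is $O(e^{-\lambda n})$. Therefore
\begin{equation}\label{eq:flat}
\sup_{s'\in\kappa_n(s)}|a_i(s,s')|=O(e^{-\lambda n})\qquad\text{for every }\lambda.
\end{equation}

\emph{The coefficients vanish.} Otherwise let $i$ be the least index such that $a_i(s,\cdot)\not\equiv0$ with positive probability. Let $d(s,s')$ be the limit, as $t\to0$, of $|t|^{-i}$ times the distance from $S(s'+t)$ to the slice of $\cM(s)$ over $x+t$. It is comparable to $|a_i(s,s')|$, with constants depending only on $s$.

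For large $n$, analytic continuation shows that $F^n$ maps $\cM(T^{-n}s)$, near its central slice, into $\cM(s)$. The local inverses of $F$ are uniformly Lipschitz. Hence
$$d(s,T^ns')\ge C^{-n}\,d(T^{-n}s,s').$$
By recurrence, $\sup d(T^{-n}s,\cdot)$ is bounded below along a subsequence. This contradicts \eqref{eq:flat}.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem A]
By Proposition~\ref{prop:LY} there is $l$ with $h(\zeta_l)>0$ and $\Gamma_l<k_l$. Take the corresponding partition $\kappa$. By \eqref{eq:kappa}, $h(\kappa)>0$.

By Lemma~\ref{lem:Y}(2), the set $Y_{x,l}(\B_d)$ contains a manifold of dimension $k_l$. So it is not contained in the variety of Theorem~\ref{thm:structure}. Thus there is a polynomial $P$ such that $P\circ Y_{x,l}$ vanishes on $S(\kappa_0(s))$ but not identically. This gives $p<d$ in Lemma~\ref{lem:germ}, and (A.3) by Lemma~\ref{lem:Y}(3). Lemma~\ref{lem:contain} gives (A.1).

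It remains to prove (A.2). For a.e. $(s,t)$, recurrence provides $k$ such that (A.1) holds at $T^{-k}s$ with $\eps>|t|b^{-k}$. The slice of $\cM(T^{-k}s)$ at parameter $t/b^k$ represents $\cN(T^{-k}(s+t))$. Applying $F^k$, we find that $S(\kappa_n(s)+t)$ lies in a representative of $\cN(s+t)$ for large $n$. These sets shrink to the point $S(s+t)$. By Lemma~\ref{lem:germ}, a function which vanishes on $S(\kappa_0(s+t))$ vanishes on the germ $\cN(s+t)$. This proves (A.2).
\end{proof}

\end{document}
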